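# Stability of the Kasner network in the exceptional Bianchi cosmologies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the four-dimensional system of ordinary differential equations that governs vacuum spacetimes of Bianchi type VI$_{-1/9}$. Its boundary carries a heteroclinic network, made of a circle of equilibria and three families of connections, which has been conjectured to describe the generic big bang singularity. We prove that this network attracts Lebesgue almost every trajectory. Some of its equilibria have two unstable directions, and we show that almost no trajectory accumulates on a connection that uses both. For almost every solution we also obtain unending oscillation, unbounded curvature and particle horizons. The proof extends a left eigenvector of the transition matrices of the network to the nonlinear flow, and compares its growth with the expansion of a volume.

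## 1 Introduction

Belinskii, Khalatnikov and Lifshitz [2] proposed that a generic vacuum spacetime approaches its singularity through an endless sequence of Kasner states. For spatially homogeneous spacetimes the Einstein equations are ODEs, and the proposal says that a heteroclinic network is an attractor. Three homogeneous families have the largest possible number of parameters: Bianchi types VIII, IX and the *exceptional* type VI$_{-1/9}$.

Much is known about the first two. Ringström proved curvature blow-up [17] and the attractor theorem for type IX [18]. Brehm [3] proved that almost every vacuum solution of type VIII or IX converges to the attractor and forms particle horizons. Solutions following prescribed heteroclinic chains are constructed by Liebscher *et al.* [13] and by Béguin and Dutilleul [1].

The third family has remained open. Hewitt *et al.* [10] conjectured, from linear analysis and simulations, that its generic solutions oscillate and approach a network of Kasner states. A new difficulty is that some equilibria have two unstable directions, so that there are *double transitions*. Heinzle *et al.* [9] argue heuristically that such transitions are eventually suppressed. Lappicy and Uggla [12] solve the equations on the boundary and describe its heteroclinic chains, and Buchner [4] studies linearisation along periodic chains. The convergent singularities of the non-exceptional models are treated by Hewitt and Wainwright [11] and Radermacher [16], and exceptional models with a stiff fluid by Oude Groeniger [14]. We know of no earlier description of the singularity for a set of positive measure of exceptional vacuum solutions.

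We prove the conjecture in vacuum, with "generic" understood as "Lebesgue almost every". For almost every solution:

- the trajectory converges to the network of single transitions;
- the oscillations never stop;
- the curvature is unbounded;
- particle horizons form.

The method has a parallel in the stability theory of heteroclinic cycles. Castro *et al.* [5] study a network with two unstable directions at each node by separating its one-dimensional connections and writing each passage as a transition matrix in logarithmic coordinates. The dominant eigenvalue and eigenvectors of the product then decide attraction. For the Kasner network, the weights in our growth estimate form one field of non-negative left eigenvectors that serves all cycles at once. In the billiard picture of Damour *et al.* [6], the quantity it defines is the Lorentz product of position and momentum. We combine it with an expanding volume, an idea due to Brehm [3].

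Section 2 fixes terminology, and Section 3 describes the network and states the theorem. Section 4 proves convergence to the boundary and Section 5 excludes the double transitions. Section 6 draws the consequences for the singularity and Section 7 lists what remains open. Some computations are placed in an appendix.

## 2 Background and notation

A *connection* is a non-constant trajectory that tends to an equilibrium in both time directions. A *heteroclinic cycle* is a closed finite chain of connections. By a *network* we mean a compact connected union of equilibria and connections, allowing a continuum of each. We write $\omega(z)$ for the $\omega$-limit set of $z$.

Suppose that near an equilibrium the small coordinates $w_1,\dots,w_m$ grow at rates $\lambda=(\lambda_1,\dots,\lambda_m)$. In the coordinates $Y_i=-\log|w_i|$ the linearised flow is $Y\mapsto Y-t\lambda$. A trajectory leaving in a direction $j$ with $\lambda_j>0$ does so when $Y_j$ reaches zero. The passage is therefore described by the *basic transition matrix*
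$$
M_jY=Y-\frac{Y_j}{\lambda_j}\,\lambda . \tag{1}
$$
These matrices go back to Field and Swift [7]; see also [5, 8, 15]. Usually the $j$-th row, which vanishes, is omitted. The stability theorems in those papers concern isolated hyperbolic equilibria and do not apply here, so all the estimates we need are proved below.

In estimates along a trajectory, $c$ and $C$ are positive constants that may depend on the trajectory and change from line to line, but do not depend on $t\ge0$. We put $L=\log(2+t)$.

## 3 The Kasner network

We use the formulation of [10]. The spacetime is the product of an interval and a three-dimensional Lie group $G$, with a left-invariant metric on each slice and Hubble scalar $H>0$. There is an orthonormal frame $e_1,e_2,e_3$ of the slices in which $e_2$ spans a fixed line of the Lie algebra and $e_2,e_3$ span a fixed plane. In this frame the shear divided by $H$ is
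$$
\begin{pmatrix}-2x&0&\sqrt3Z\\0&x+\sqrt3y&\sqrt3X\\ \sqrt3Z&\sqrt3X&x-\sqrt3y\end{pmatrix},
$$
and the commutators divided by $H$ are determined by two numbers $N$ and $A>0$. In the notation of [10], $(x,y,X,Z,N,A)=(\Sigma_+,\Sigma_-,\Sigma_\times,\Sigma_2,N_-,A)$.

Our time $t$ is minus the time of [10]. Thus proper time $T$ satisfies $dT=-dt/H$, and the singularity is at $t=+\infty$. Set
$$
u=1+x,\qquad s=x+\sqrt3y,\qquad K=N^2+4A^2,\qquad Q=X^2+Z^2+K .
$$
The vacuum Einstein equations are $\dot H=(3-2K)H$ and
$$
\begin{aligned}
\dot x&=2Kx-3Z^2+2N^2+6A^2,\\
\dot y&=2Ky+\sqrt3\,(Z^2-2X^2+2N^2-2A^2),\\
\dot X&=(2K+2\sqrt3y)X+8NA,\\
\dot N&=(2K-2-2s)N-6XA,\\
\dot Z&=(2K+3x-\sqrt3y)Z,\\
\dot A&=(2K-2u)A,
\end{aligned}\tag{2}
$$
subject to the invariant constraints
$$
x^2+y^2+Q=1,\qquad sA=XN. \tag{3}
$$
In particular $|s|\le2$ and $0\le u\le2$. The exceptional solutions are those with $Z\ne0$, and by symmetry we may take $Z>0$. The state space $\mathcal S$ is the four-dimensional manifold defined by (3) and $A,Z>0$. "Almost every" refers to any smooth volume on $\mathcal S$.

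With $\xi=N/A$, so that $s=X\xi$, equations (2) give
$$
\dot u=2Ku-3Z^2-2A^2,\qquad \dot s=2Ks+8N^2-6X^2,\qquad \dot\xi=-2\sqrt3y\,\xi-6X. \tag{4}
$$
Along a trajectory we define the non-decreasing function
$$
P(t)=\exp\Big(2\int_0^tK\,dt'\Big).
$$

The circle $Q=0$ consists of equilibria, the *Kasner points*. They represent flat spacetime only at $(x,y)=(-1,0)$ and $(\frac12,\pm\frac{\sqrt3}2)$, where $s\in\{-1,2\}$. The eigenvalues in the directions $X,N,Z$ are
$$
\lambda=\big(2\sqrt3y,\;-2-2s,\;3x-\sqrt3y\big).
$$
The *Kasner network* is the subset of (3) given by
$$
\mathcal A=\{A=0,\ XN=XZ=NZ=0\}.
$$
By (4), it consists of the Kasner circle and three families of connections:

- the *frame transitions* with $X\ne0$, along which $x$ is constant and $s$ decreases;
- the *frame transitions* with $Z\ne0$, along which $s$ is constant and $x$ decreases;
- the *curvature transitions*, with $N\neq0$, along which $u/(4+s)$ is constant and $s$ increases.

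A curvature transition projects onto a chord of the circle whose extension passes through $(-1,-\sqrt3)$. The tangents from this point touch the circle where $s=-1$. Hence every curvature transition starts at a point with $s<-1$, which is not flat.

On two arcs of the circle, $\lambda$ has two positive entries. The boundary $A=0$ accordingly also contains the *double transitions*, on which $XZ\neq0$ or $NZ\neq0$. They do not belong to $\mathcal A$.

Now regard $\lambda$ as a function on the whole set (3), and define the row vector
$$
v=\Big(\frac{4+s}6,\ \frac12,\ \frac u3\Big).
$$
Its entries are non-negative, and the first two are at least $1/3$. By Appendix A.1,
$$
v\cdot\lambda=-Q,\qquad \dot v=2Kv-\Big(X^2+\tfrac{16}3A^2,\ K,\ Z^2+\tfrac23A^2\Big). \tag{5}
$$

**Lemma 3.1.** *Let a connection in $\mathcal A$ leave the Kasner point $p$ in the direction $j\in\{X,N,Z\}$ and end at $p'$. Let $M_j$ be the matrix (1) at $p$. Then*
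$$
v(p')M_j=\Lambda\,v(p),\qquad \Lambda=\exp\Big(2\int_{-\infty}^\infty K\,dt\Big)\ge1,
$$
*where the integral is taken along the connection. In particular, $v$ is a left eigenvector of the product of the transition matrices along any cycle in $\mathcal A$.*

*Proof.* At $p$ we have $v\cdot\lambda=0$, so $v(p)M_j=v(p)$. By (5), the two entries of $v$ other than the $j$-th are multiplied by $\Lambda$ along the connection. The $j$-th entry plays no role, because the $j$-th row of $M_j$ vanishes. ∎

The lemma suggests that the logarithmic coordinates grow no faster than $P$. We will see that volume grows like $P^2$. Near a double transition only one logarithmic coordinate is large, which leaves too little room for a set of positive measure. Making this precise leads to our main result.

**Theorem 3.2.** *For almost every $z\in\mathcal S$ the following hold.*

*(a) $A+|XN|\le C\exp(-ct^{1/13})$.*

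*(b) $|XZ|+|NZ|=O(t^{-k})$ as $t\to\infty$, for every $k$. Hence $\omega(z)\subset\mathcal A$.*

*(c) $\omega(z)$ contains a curvature transition. In particular, the solution does not converge.*

*(d) The Kretschmann scalar $R_{abcd}R^{abcd}$ is unbounded as $t\to\infty$.*

*(e) Particle horizons form: past-directed causal curves starting on the slice $t=0$ project to curves of uniformly bounded length in $G$, for any fixed left-invariant Riemannian metric.*

Some solutions must be excluded. For instance, $\mathcal S$ contains the Robinson–Trautman equilibrium $(x,y,X,Z,N,A)=(-\frac13,\frac{\sqrt3}9,0,\frac{\sqrt{15}}9,0,\frac1{\sqrt6})$.

## 4 Stability of the network

In this section we prove Theorem 3.2(a). Measure theory enters only through the first two lemmas.

### 4.1 An invariant volume

**Lemma 4.1.** *There is a smooth positive measure $\mu$ on $\mathcal S$ with the following property. If $f\ge0$ is $\mu$-integrable and $\varepsilon>0$, then for almost every $z\in\mathcal S$*
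$$
\int_0^\infty f(z(t))\,P(t)^{2-\varepsilon}\,dt<\infty .
$$

*Proof.* Let $\mathcal C=\mathbb R^3\times(0,\infty)^2$, with coordinates $w=(x,X,\xi,Z,A)$. On $\mathcal C$ put
$$
y=\frac{X\xi-x}{\sqrt3},\qquad N=A\xi,\qquad h=(x^2+y^2+X^2+Z^2+N^2+4A^2)^{1/2}.
$$
Then $\mathcal S=\{h=1\}$. Let positive numbers act on $\mathcal C$ by multiplying $x,X,Z,A$ and fixing $\xi$. Every point is uniquely of the form $hz$ with $z\in\mathcal S$. The measure
$$
d\nu=dx\,dX\,d\xi\,\frac{dZ}{Z}\,\frac{dA}{A}
$$
is homogeneous of degree two, so $d\nu=h\,dh\,d\mu(z)$ for a smooth positive measure $\mu$.

The formula $\Psi_t(hz)=(h/P(t))\,z(t)$ defines a flow on $\mathcal C$. By (2) and (4) its generator is $V/h$, where
$$
V=\big(2N^2+6A^2-3Z^2,\ \ 2\sqrt3yX+8NA,\ \ -2\sqrt3y\xi-6X,\ \ (3x-\sqrt3y)Z,\ \ -2(h+x)A\big).
$$
The five contributions to the divergence of $V$ with respect to $\nu$ are
$$
0,\qquad 4X\xi-2x,\qquad -4X\xi+2x,\qquad 0,\qquad -2A\,\partial_Ah=-\frac{2(N^2+4A^2)}{h}.
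$$
From the definition of $\Psi_t$ we also have $V\cdot\nabla h=h\dot h=-2(N^2+4A^2)$. Hence $\operatorname{div}_\nu V=(V\cdot\nabla h)/h$, which means $\operatorname{div}_\nu(V/h)=0$. So $\Psi_t$ preserves $\nu$.

Let $F(hz)=f(z)h^{\varepsilon-2}\mathbf 1_{h\le2}$, which is $\nu$-integrable, and let $B=|\dot h|\,\mathbf 1_{1\le h\le2}$. Since $h$ is strictly decreasing, the integral of $B$ along any trajectory is at most $1$. Therefore
$$
\int B(w)\int_0^\infty F(\Psi_tw)\,dt\,d\nu=\int F(w)\int_0^\infty B(\Psi_{-t}w)\,dt\,d\nu\le\int F\,d\nu<\infty .
$$
As $B>0$ on $\{1\le h\le2\}$, the integral $\int_0^\infty F(\Psi_tw)\,dt$ is finite for almost every $w=hz$ in this set. There $F(\Psi_tw)=f(z(t))(P(t)/h)^{2-\varepsilon}$, and the lemma follows. ∎

On $\mathcal S$ define
$$
\alpha=-\log A,\qquad \ell=-\log Z,\qquad \rho=\big((y-\sqrt3A)^2+Z^2\big)^{1/2},\qquad \psi=Z\,(X^2+N^2)^{1/2}.
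$$
By (3), $\alpha\ge\log2$ and $\ell\ge0$.

**Lemma 4.2.** *The following functions are $\mu$-integrable, for every $\kappa\in(0,1]$:*
$$
f_1=\frac{|s|^{-1/2}}{(1+\alpha)^3(1+\ell)^2},\qquad f_2=\frac{Z^2\rho^{-5/2}}{(1+\alpha)^3},\qquad f_{3,\kappa}=\frac{\psi^\kappa}{(1+\alpha)^{9/8}} .
$$

The proof is in Appendix A.2.

Call $z\in\mathcal S$ *typical* if $\int_0^\infty fP^{15/8}dt<\infty$ along its trajectory for $f=f_1$, for $f=f_2$, and for $f=f_{3,\kappa}$ with $\kappa=1,\frac12,\frac13,\dots$ By Lemmas 4.1 and 4.2, almost every point is typical. **From now on we fix a typical trajectory.**

### 4.2 Convergence to the boundary

**Lemma 4.3.** *We have*
$$
\int_0^\infty\frac{|s|^{-1/2}}{(1+t)^5}\,dt<\infty,\qquad P\le C(1+t)^5,\qquad \int_0^tQ\,dt'\le CL .
$$

*Proof.* The derivatives of $\alpha$ and $\ell$ are bounded, so $1+\alpha$ and $1+\ell$ are at most $C(1+t)$. The integral condition for $f_1$ then gives
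$$
\int_0^\infty|s|^{-1/2}P\,(1+t)^{-5}dt<\infty .
$$
The first claim follows because $P\ge1$. The second follows because $\dot P=2KP\le2\sqrt2\,|s|^{-1/2}P$.

Thus $\int_0^tK=\frac12\log P\le CL$. Integrating the first two equations in (4) gives
$$
3\int_0^tZ^2\le2+4\int_0^tK,\qquad 6\int_0^tX^2\le4+12\int_0^tK,
$$
which proves the third claim. ∎

The decay of $A$ is slow near the flat point $u=0$. We control the approach to that point with $W=u^2-A^2$, which is the monotone function of [11] when $Z=0$. By Appendix A.1,
$$
\dot W=4KW-6uZ^2,\qquad u-A\ge\tfrac12\rho^2>0. \tag{6}
$$

**Proposition 4.4.** *We have $\alpha\ge ct^{1/13}$ and $W\ge c(1+t)^{-24}$.*

*Proof.* Let $\sigma(t)=2\int_0^tu$. This function is increasing, $\sigma\le4t$, and by (2)
$$
\alpha=\alpha(0)+\sigma-\log P. \tag{7}
$$
Since $W\ge u(u-A)\ge(u-A)^2$, relations (6) give
$$
\frac{d}{dt}W^{-1/8}\le\frac34\,Z^2\,\frac uW\,W^{-1/8}\le\frac34\,Z^2(u-A)^{-5/4}\le C(1+\alpha)^3f_2 .
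$$
By (7), $1+\alpha(t')\le C(1+\sigma(t))$ for $t'\le t$. As $f_2$ is integrable in time, we obtain $W^{-1/8}\le C(1+\sigma)^3$, that is,
$$
W\ge c(1+\sigma)^{-24}.
$$
This proves the second claim. It also gives $\dot\sigma=2u\ge2\sqrt W\ge c(1+\sigma)^{-12}$, so $1+\sigma\ge ct^{1/13}$. The first claim follows from (7), the bound $\log P\le CL$, and $\alpha\ge\log 2$. ∎

Since $|XN|=|s|A\le2A$, this proves Theorem 3.2(a).

## 5 Instability of the double transitions

We now carry Lemma 3.1 over to the flow in $\mathcal S$.

### 5.1 Logarithmic coordinates

The hyperplanes $X=0$ and $N=0$ are not invariant when $A>0$, so $\log|X|$ and $\log|N|$ become singular along trajectories. We use instead
$$
Y=(a,b,\ell),\qquad a=\tfrac12\log(1+\xi^2),\qquad b=-\tfrac12\log(A^2+N^2).
$$
All three entries are non-negative, and $a+b=\alpha$. Where $|s|$ is bounded away from zero, $Y$ differs from $-(\log|X|,\log|N|,\log Z)$ by a bounded amount. From (2) and (4),
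$$
\dot Y=-\lambda+(g,\ -g-2K,\ -2K),\qquad g=\frac{2\sqrt3y-6s}{1+\xi^2}. \tag{8}
$$
So $Y$ follows the linear flow of Section 2, up to the terms $K$ and $g$. The first is controlled by Lemma 4.3. The second needs an argument, because $g$ need not be small near the two Kasner points with $s=0$.

**Lemma 5.1.** *We have $\int_0^t|g|\,dt'\le CL^2$.*

*Proof.* Clearly $|g|\le C/(1+\xi^2)$. Let $\eta=(1+t)^{-20}$. When $s\neq0$ we have $1/(1+\xi^2)=X^2/(X^2+s^2)$, which is at most $4X^2$ if $|s|\ge\frac12$.

If $|s|\le\frac12$, then $x^2\le2s^2+6y^2\le\frac12+6y^2$, and (3) gives $1\le14y^2+2Q$. In all cases, therefore,
$$
\frac1{1+\xi^2}\le6Q+14\,\frac{y^2X^2}{X^2+\eta}+\mathbf 1_{\{s^2<\eta\}}. \tag{9}
$$
By Lemma 4.3 the first term has integral at most $CL$. The last term is at most $\eta^{1/4}|s|^{-1/2}$, which is integrable on $[0,\infty)$ by the same lemma.

For the middle term let $\Gamma=y\log(X^2+\eta)$. Using $XN=sA$,
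$$
\dot\Gamma=4\sqrt3\,\frac{y^2X^2}{X^2+\eta}+\dot y\log(X^2+\eta)+y\,\frac{4KX^2+16sA^2+\dot\eta}{X^2+\eta}.
$$
We have $|\log(X^2+\eta)|\le CL$ and $|\dot y|\le CQ$. Hence
$$
4\sqrt3\int_0^t\frac{y^2X^2}{X^2+\eta}\le CL+CL\int_0^tQ+\int_0^t\Big(4K+\frac{32A^2}{\eta}+\frac{20}{1+t'}\Big)dt'.
$$
By Proposition 4.4, $A^2/\eta$ is integrable on $[0,\infty)$. By Lemma 4.3 the right-hand side is at most $CL^2$. ∎

### 5.2 Growth along the eigenvector

**Proposition 5.2.** *We have $1+\alpha\le CPL^2$. Consequently $P\ge ct^{1/13}L^{-2}$, and $P\to\infty$.*

*Proof.* Let $J=v\cdot Y$. The entries of $v$ and $Y$ are non-negative, so $J\ge(a+b)/3=\alpha/3$.

The second identity in (5) gives $\dot v\cdot Y\le2KJ$. The first identity, together with (8), gives
$$
v\cdot\dot Y=Q-K-\tfrac23uK+\tfrac16(1+s)g\le Q+|g| .
$$
Therefore
$$
\frac{d}{dt}\,\frac JP\le\frac{Q+|g|}{P}\le Q+|g| .
$$
Lemmas 4.3 and 5.1 now give $J\le CPL^2$. The lower bound for $P$ follows from Proposition 4.4. ∎

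**Proposition 5.3.** *For every $k$ we have $\psi=O(t^{-k})$ as $t\to\infty$.*

*Proof.* By Proposition 5.2, for large $t$,
$$
\frac{P^{15/8}}{(1+\alpha)^{9/8}}\ge cP^{3/4}L^{-9/4}\ge c\,t^{3/52}L^{-15/4}\ge c\,t^{1/20}.
$$
The integral condition for $f_{3,\kappa}$ thus gives $\int_0^\infty\psi^\kappa t^{1/20}dt<\infty$.

By (2), $Z$ and the pair $(X,N)$ satisfy linear equations with bounded coefficients, so $|\dot\psi|\le C\psi$. Hence
$$
\psi(t)^\kappa\le C\int_t^{t+1}\psi^\kappa\,dt'\le Ct^{-1/20}.
$$
Since $\kappa$ can be taken arbitrarily small, the claim follows. ∎

Together with part (a), this proves Theorem 3.2(b).

## 6 The singularity

Convergence to $\mathcal A$ would still allow convergence to a single Kasner point, or an endless sequence of frame transitions, which only rotate the frame. The next result excludes both.

**Proposition 6.1.** *We have $\limsup_{t\to\infty}|N|>0$.*

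*Proof.* Suppose that $N\to0$, so that $K\to0$. Since $P\to\infty$, we have $\int_0^\infty K=\infty$.

We first show that $s\to-1$. By (2) and (3),
$$
\frac{d}{dt}N^2=-4(1+s-K)N^2-12sA^2 .
$$
Fix $\delta>0$, and let $[t_1,t_2]$ be an interval on which $|1+s|\ge\delta$. Take $t_1$ so large that $K\le\delta/2$ from then on. The factor $1+s-K$ has constant sign on the interval, so
$$
2\delta\int_{t_1}^{t_2}N^2\le N(t_1)^2+N(t_2)^2+24\int_{t_1}^\infty A^2 .
$$
Thus $\int_{t_1}^{t_2}K\to0$ as $t_1\to\infty$, uniformly over such intervals. In particular, the solution cannot remain in $\{|1+s|\ge\delta\}$ forever.

Moreover $\dot s\le12K$ by (4), so $s$ cannot increase by $\delta$ on a sufficiently late interval of this kind. An excursion from $-1+\delta$ to $-1+2\delta$ would require such an increase. So would the return from $-1-2\delta$ to $-1-\delta$. Hence $|1+s|<2\delta$ for large $t$, and $s\to-1$.

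As $\ddot s$ is bounded, it follows that $\dot s\to0$, and then $X\to0$ by (4). Now (3) and (4) give
$$
Z^2=\tfrac23u(3-2u)+o(1),\qquad \dot u=-2u(3-2u)+o(1).
$$
The first relation shows that $u\le\frac32+o(1)$. The second then shows that $u\to\frac32$ or $u\to0$.

If $u\to\frac32$, then $\dot Z/Z\to3$, which is impossible because $0<Z\le1$.

If $u\to0$, then $\dot Z/Z\to-3$. By Proposition 4.4, $Z^2/W$ is then integrable in time. Integrating $\dot W/W=4K-6uZ^2/W$ gives $W\ge cP^2\to\infty$, whereas $W\le4$. ∎

By Theorem 3.2(b) and Proposition 6.1, $\omega(z)$ contains a point of $\mathcal A$ with $N\neq0$. Being closed and invariant, it contains the curvature transition through that point, with its endpoints. This proves (c).

For (d), recall that the Riemann tensor of a homogeneous vacuum spacetime is quadratic in $H$, the shear and the commutators of the frame. So $H^{-4}R_{abcd}R^{abcd}$ is a polynomial in $(x,y,X,Z,N,A)$. At a Kasner point with exponents $p_1,p_2,p_3$ it is a non-zero multiple of $p_1p_2p_3$, which vanishes only at the flat points. The initial point of a curvature transition is not flat, and $H\ge H(0)e^t$. This proves (d).

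It remains to prove (e). Let $E_i=e_i/H$, regarded as a curve in the Lie algebra, and fix a norm there.

**Proposition 6.2.** *We have $|E_i|\le C\exp(-ct^{1/13})$ for $i=1,2,3$.*

*Proof.* The frame is orthonormal and adapted to a fixed line and plane. It therefore evolves by the triangular matrix whose symmetric part is determined by the expansion tensor:
$$
\dot E_2=r_2E_2,\qquad \dot E_3=r_3E_3+2\sqrt3XE_2,\qquad \dot E_1=r_1E_1+2\sqrt3ZE_3,
$$
where
$$
r_1=2K-2-2x,\qquad r_2=2K-2+x+\sqrt3y,\qquad r_3=2K-2+x-\sqrt3y .
$$
Let $R_i=\exp\int_0^tr_i$. By (2), $R_1$ and $R_3$ are constant multiples of $A$ and $AZ/P$, respectively. In particular $R_3/R_1\le C$. By (8), Lemma 5.1 and $a\ge0$,
$$
\frac{R_2}{R_3}=\exp\Big(a(0)-a(t)+\int_0^tg\Big)\le Ce^{CL^2}.
$$
Now $E_2/R_2$ is constant, and
$$
\Big|\frac{d}{dt}\frac{E_3}{R_3}\Big|\le C\,\frac{R_2}{R_3},\qquad \Big|\frac{d}{dt}\frac{E_1}{R_1}\Big|\le C\,\frac{|E_3|}{R_3}.
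$$
Integrating these in turn gives $|E_i|/R_i\le Ce^{CL^2}$ for each $i$. Hence $|E_i|\le CAe^{CL^2}$, and Proposition 4.4 finishes the proof. ∎

A causal curve parametrised by $t$ projects to a curve in $G$ with velocity $\sum_i\beta_iE_i$, where $\sum_i\beta_i^2\le1$. Its length is at most $\sum_i\int_0^\infty|E_i|\,dt<\infty$. This proves (e) and completes the proof of Theorem 3.2.

## 7 Concluding remarks

Together with the theorems of Ringström [17, 18] and Brehm [3], Theorem 3.2 establishes convergence to the Kasner network, curvature blow-up and particle horizons for almost every vacuum solution in all three of the largest homogeneous families. Part (b) also confirms, for these models, the suppression of multiple transitions predicted in [9].

The argument never follows an individual chain of connections. This is possible because the vector $v$ of Lemma 3.1 is common to all cycles and has non-negative entries. The same approach may be useful for other networks with several unstable directions at a node.

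Three questions are left open. We do not show that $\omega(z)$ is all of $\mathcal A$ for almost every $z$, or that successive Kasner states have the statistics predicted by the Gauss map. We do not treat perfect fluids, which the conjecture in [10] also covers. Finally, we have made no attempt to optimise the exponent $1/13$.

## A Proofs

### A.1 Identities (5) and (6)

Substituting $\sqrt3y=s-x$ gives
$$
3\,v\cdot\lambda=(4+s)(s-x)-3(1+s)+(1+x)(4x-s)=4x^2-2xs+s^2-3=3(x^2+y^2-1),
$$
so $v\cdot\lambda=-Q$ by (3). By (4),
$$
\dot s-2K(4+s)=-6X^2-32A^2,\qquad \dot u-2Ku=-3Z^2-2A^2 .
$$
These give the first and third entries of $\dot v$ in (5). The second entry is $0=2K\cdot\frac12-K$.

For (6), we compute
$$
\dot W=2u(2Ku-3Z^2-2A^2)-2A^2(2K-2u)=4KW-6uZ^2 .
$$
Let $d=u-A$. Using both constraints (3),
$$
d(2-d)=1-(x-A)^2=y^2+X^2+Z^2+N^2+3A^2+2xA=\rho^2+(X+N)^2 .
$$
Since $d(2-d)\le2d$, we obtain $d\ge\rho^2/2$.

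### A.2 Lemma 4.2

In the notation of the proof of Lemma 4.1,
$$
\int f\,d\mu=\frac83\int_{1/2\le h\le1}f(w/h)\,d\nu .
$$
On this shell, each of the three functions changes by a bounded factor if its formula is evaluated at $w$ instead of $w/h$. The shell is contained in the set where $|x|\le1$, $\alpha,\ell\ge0$, and $(X,\xi)$ lies in
$$
D_A=\{|X|\le1,\ |A\xi|\le1,\ |X\xi|\le2\}.
$$
Also $d\nu=dx\,dX\,d\xi\,d\ell\,d\alpha$.

With $s=X\xi$ and $N=A\xi$, the area element is
$$
dX\,d\xi=\frac{dX\,ds}{|X|}=\frac{dN\,ds}{|N|},
$$
and $A|s|\le|X|\le1$ on $D_A$. Therefore
$$
\int_{D_A}|s|^{-1/2}dX\,d\xi\le2\int_{-2}^2|s|^{-1/2}\big(\alpha+\big|\log|s|\big|\big)\,ds\le C(1+\alpha), \tag{10}
$$
$$
\int_{D_A}\big(|X|^\kappa+|N|^\kappa\big)\,dX\,d\xi\le\frac{16}{\kappa}. \tag{11}
$$
In particular, the area of $D_A$ is at most $C(1+\alpha)$.

For $f_1$, inequality (10) leaves the convergent integral $\iint(1+\alpha)^{-2}(1+\ell)^{-2}\,d\alpha\,d\ell$.

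For $f_2$, put $m=y-\sqrt3A=(X\xi-x)/\sqrt3-\sqrt3A$. Then
$$
\int_0^1Z^2(m^2+Z^2)^{-5/4}\,\frac{dZ}{Z}\le2|m|^{-1/2}.
$$
The integral of $|m|^{-1/2}$ over $|x|\le1$ is bounded uniformly in the other variables. Integrating over $D_A$ leaves $C\int(1+\alpha)^{-2}d\alpha<\infty$.

For $f_{3,\kappa}$, we have $\psi^\kappa\le e^{-\kappa\ell}(|X|^\kappa+|N|^\kappa)$. Inequality (11) leaves the convergent integral $\iint e^{-\kappa\ell}(1+\alpha)^{-9/8}\,d\alpha\,d\ell$. ∎
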